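\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\FF{\mathbb F}
\def\d{\partial}
\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\ph{\varphi}
\def\om{\omega}
\def\ot{\otimes}
\def\wti{\widetilde}
\def\g{\mathfrak g}
\def\dd{\mathfrak d}
\def\kk{\mathfrak k}
\def\ff{\mathfrak f}
\def\nn{\mathfrak n}
\def\fs{\mathfrak s}
\def\fsl{\mathfrak{sl}}
\def\fsp{\mathfrak{sp}}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\LL{\mathcal L}
\def\N{\mathcal N}
\def\PP{\mathcal P}
\def\R{\mathcal R}
\def\X{\mathcal X}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
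\DeclareMathOperator{\Cur}{Cur}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lead}{lead}

\begin{document}

\title{Classification of simple Lie conformal algebras of bounded locality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The commutators of chiral fields in a conformal field theory, or in a
vertex algebra, are governed by a Lie conformal algebra \cite{K1}. Over
a field $\FF$ of characteristic zero, this is an $\FF[\d]$-module $R$
with a bracket $[a_\la b]=\sum_n\frac{\la^n}{n!}a_{(n)}b\in R[\la]$
such that
\begin{gather*}
[\d a_\la b]=-\la[a_\la b],\qquad [a_\la\d b]=(\d+\la)[a_\la b],\qquad
[b_\la a]=-[a_{-\la-\d}b],\\
[a_\la[b_\mu c]]-[b_\mu[a_\la c]]=[[a_\la b]_{\la+\mu}c].
\end{gather*}
The simple ones that are finitely generated over $\mathbb C[\d]$ were
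determined by D'Andrea and Kac \cite{DK}. Fattori and Kac \cite{FK}
treated superalgebras, and Bakalov, D'Andrea and Kac \cite{BDK} treated
several variables. In all three papers finiteness makes the
annihilation algebra linearly compact, so that Cartan's list, or its
super version, can be applied.

For algebras with infinitely many fields, two classification problems
have been posed. One concerns algebras of finite growth \cite{K2}. The
other, stated by Xu \cite{X3}, concerns algebras of \emph{finite
degree}: $R=\FF[\d]\ot V$, and the brackets of elements of $V$ have
bounded degree in $\la$ and $\d$. The quadratic algebras among them
correspond to Gelfand--Dorfman algebras \cite{GD,X1}. The geometric form
of the second problem asks for the local Lie algebras of Shiga and
Kirillov \cite{Sh,Ki}, that is, for the Lie brackets given by
bidifferential operators.

Kirillov found all local Lie algebras of rank one. Families of simple
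conformal algebras of finite degree were constructed in
\cite{X1,X2,HW}, and the graded simple conformal algebras with
components of rank at most one were classified in \cite{XYL}. Other
characterizations of Lie algebras of vector fields, such as those in
\cite{R,CLY,M}, assume a polynomial identity or a bound on growth.

Here we solve the second problem, with no assumption on rank, growth or
grading. We say that $R$ has \emph{bounded locality} if $R=\FF[\d]V$
for a subspace $V$ such that $V_{(n)}V=0$ for all large $n$. In other
words, the poles in the operator products of the fields from $V$ have
bounded order. Every algebra of finite degree has this property.

\begin{theorem}\label{main}
The simple Lie conformal algebras of bounded locality are exactly the
following ones (they are constructed in Section \ref{examples}):
\begin{enumerate}
\item $R(L,T,t)$, where $L$ is of general type $W$;
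\item $R(L,T,t)$, where $L$ is of divergence-free type $S$;
\item $R(L,T,t)$, where $L$ is of Hamiltonian or contact type $H$, $K$;
\item $\Cur\fs$, where $\fs$ is an arbitrary simple Lie algebra.
\end{enumerate}
\end{theorem}

In (1)--(3), $L$ is a Lie algebra of vector fields with coefficients in
a differentially simple commutative algebra. Its rank may be infinite.
The same proof gives an intrinsic description of these Lie algebras.

\begin{theorem}\label{mainlie}
A central simple Lie algebra over $\FF$ is of Cartan type if and only if
it is spanned by the modes of a family of formal distributions which are
pairwise local of bounded order, and one of which has infinitely many
linearly independent modes.
\end{theorem}

This answers the algebraic form of Kirillov's problem for central simple
algebras, in any rank and any number of variables (Corollary
\ref{kirillov}). We do not treat superalgebras.

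As in \cite{DK,FK}, we view the annihilation algebra of $R$, modulo its
center, as a minimal ideal $L$ of a larger Lie algebra. Since $L$ is not
linearly compact, neither the Cartan--Guillemin theorem nor Cartan's
list is available. Our first step replaces the former: either $R$ is a
current algebra, or $L$ acts by derivations on a field $K$, and every
distribution from $R$ is supported at $z=t$ for a single element
$t\in K$ (Theorem \ref{realization}). It rests on a quadratic identity
like the one of Billig and Futorny \cite{BF}. Compare also the local
functions of Petukhov and Sierra \cite{PS}.

In the second step we show that the isotropy algebra consists of
operators of finite rank and contains one of rank one. As in
Guillemin, Quillen and Sternberg \cite{GQS}, this leaves four geometries
(Proposition \ref{geometries}).

At this point $L$ is only known to be a subalgebra of an algebra of
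Cartan type. The third step finds a ring $A\subset K$ over which $L$
itself is of Cartan type (Theorem \ref{cartan}). In the last step we
recover $R$ from $L$ (Section \ref{conformal}).

\section{Formal Distributions and Algebras of Cartan Type}

\subsection{Basic definitions}

A \emph{distribution} with values in a vector space $M$ is a linear map
$a:\FF[z]\to M$, $f\mapsto a_f$. We also write it as $a(z)$, and call
the vectors $a_n=a_{z^n}$ its \emph{modes}. A two-sided formal
distribution is treated as the family of its one-sided tails.
Distributions in several variables are defined in the same way. If $M$
is a module over a commutative algebra $C$, we extend $a$ to $C[z]$ by
$C$-linearity, and set $(qa)_f=a_{qf}$ for $q\in C[z]$.

A family $\F$ of distributions with values in a Lie algebra $L$ is
\emph{$N$-local} if $(z-w)^N[a(z),b(w)]=0$ for all $a,b\in\F$. We always
replace $\F$ by its linear span. We call $\F$ \emph{degenerate} if there
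is $d$ such that
\begin{equation}\label{deg}
(z-w)^d\,[a(z),u\,b(w)]=0\qquad\text{for all } a,b\in\F,\ u\in U(L),
\end{equation}
where $u$ acts in the adjoint representation.

Let $K\supset\FF$ be a field and let $t\in K$ be transcendental. A
\emph{$t$-distribution} with values in a $K$-space is one of the form
\[
a_f=\sum_{j=0}^k f^{(j)}(t)\,a_{[j]}.
\]
This is equivalent to $(z-t)^{k+1}a=0$. If $a_{[k]}\ne0$, we call $k$
the \emph{order} and $a_{[k]}$ the \emph{leading coefficient}. Since
$j!\,a_{[j]}$ is the value of $a$ on $(z-t)^j$, the coefficients are
$\FF[t]$-linear combinations of the modes. We shall often use the
following rule:
\begin{equation}\label{top}
\begin{gathered}
\text{the distribution }\ f(z)g(w)\mapsto
\sum_{i+j\le n}f^{(i)}(t)g^{(j)}(t)\,m_{ij}\\
\text{takes the value }\ n!\sum_{i+j=n}(-1)^jm_{ij}\ \text{ on }(z-w)^n.
\end{gathered}
\end{equation}
For $u,v\in\Der K$ and $f,g\in\FF[t]$ we have
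\begin{equation}\label{bracket}
[fu,gv]=fg\,[u,v]+fg'\,u(t)\,v-f'g\,v(t)\,u .
\end{equation}
Hence the $t$-distributions of order at most $m$ with values in $\Der K$
form a $(2m+2)$-local family.

\subsection{Some examples}\label{examples}

The current algebra $\Cur\fs$ is $\FF[\d]\ot\fs$ with
$[a_\la b]=[a,b]$ for $a,b\in\fs$. It has bounded locality, and it is
simple if $\fs$ is simple.

Let $A$ be a commutative unital $\FF$-algebra without zero divisors, and
let $K$ be its field of fractions. The Lie algebras $L\subset\Der A$ in
the next three examples are said to be of \emph{Cartan type} over $A$.

\begin{example}[Type $W$]
$L$ is a non-zero subalgebra of $\Der A$ such that $AL=L$.
\end{example}

\begin{example}[Type $S$]
Let $\LL$ be of type $W$. Let $\dv:\LL\to A$ be an $\FF$-linear map with
$\dv(\ph v)=\ph\dv v+v(\ph)$ and $\dv[u,v]=u(\dv v)-v(\dv u)$. Then $L$
is the image of the $\FF$-linear map
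\[
\curl:\Lambda^2_A\LL\to\LL,\qquad
\curl(u\wedge v)=[u,v]+(\dv u)v-(\dv v)u .
\]
It is an ideal in the kernel of $\dv$.
\end{example}

\begin{example}[Types $H$ and $K$]
Let $\PP$ be a torsion-free $A$-module of rank one with a Jacobi
bracket. This is a Lie bracket such that
\begin{equation}\label{jacobi}
\{h,\ph k\}=\ph\{h,k\}+X_h(\ph)k\qquad(h,k\in\PP,\ \ph\in A)
\end{equation}
for some $X_h\in\Der A$. Then $L$ is the span of the derivations
$X_{\{h,k\}}=[X_h,X_k]$. Poisson brackets and contact brackets are of
this form.
\end{example}

In all three cases $L$ is spanned by the images of differential
operators $A\to\Der A$ of order at most two, namely
\begin{equation}\label{Delta}
\Delta(\ph)=\ph v,\qquad \Delta(\ph)=\curl(\ph\,u\wedge v),\qquad
\Delta(\ph)=X_{\{\ph h,k\}} .
\end{equation}
The elements $\Delta(1)$ already span $L$.

We call a transcendental element $t\in K$ \emph{subintegral} over $A$ if
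some $t$-distribution $e$ with $e_0=1$ takes all its values in $A$. This
holds if $t\in A$. In general it places $t$ in the seminormalization of
$A$, by the criterion of Roberts and Singh \cite{RS}. The distributions
$f\mapsto\Delta(e_f)$ prove the following lemma.

\begin{lemma}\label{spanned}
If $L$ is of Cartan type over $A$ and $t$ is subintegral over $A$, then
$L$ is spanned by the modes of $L$-valued $t$-distributions of bounded
order. \hfill$\Box$
\end{lemma}

\begin{example}\label{datum}
A \emph{Cartan datum} $(L,T,t)$ consists of a non-abelian Lie algebra
$L$ of Cartan type over $A$, a derivation $T$ of $A$, and a subintegral
element $t$, subject to three conditions:
\begin{enumerate}
\item $T(t)=1$ and $L(t)\neq0$;
\item $\ad T$ preserves $L$ and is locally nilpotent on it;
\item neither $A$ nor $L$ has a non-trivial ideal stable under $L+\FF T$.
\end{enumerate}
For simplicity criteria see \cite{J,AA}. Let $\R$ be the space of
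$L$-valued $t$-distributions with $[T,a_f]=a_{f'}$. It is a Lie
conformal algebra: $(\d a)_f=-a_{f'}$, and the products are determined
by
\begin{equation}\label{ope}
[a_f,b_g]=\sum_n\frac1{n!}\,(a_{(n)}b)_{f^{(n)}g}.
\end{equation}
We define $R(L,T,t)$ to be the derived algebra $\R'$.

For instance, let $A=O[t]$, $T=\d/\d t$, and let $L=L_0[t]$ be of type
$W$, where $L_0$ is the centralizer of $T$. Then $\R=\FF[\d]\ot L_0$,
and \eqref{bracket} gives
\[
[u_\la v]=[u,v]-(\d+\la)\,u(t)v-\la\,v(t)u .
\]
For $O=\FF$ this is the Virasoro conformal algebra.
\end{example}

\begin{lemma}\label{reconstruction}
The algebra $R(L,T,t)$ is simple and has bounded locality. It is the
only perfect subalgebra of $\R$ whose modes span $L$.
\end{lemma}

\begin{proof}
On the space of all $L$-valued $t$-distributions put
$(Ta)_f=[T,a_f]-a_{f'}$. This operator applies $\ad T$ to the
coefficients, so it is locally nilpotent. Its kernel is $\R$, and
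$[T,z]=1$. Neither $T$ nor $z$ raises the order. Hence the whole space
is $\FF[z]\ot\R$, compatibly with the filtration by order. By Lemma
\ref{spanned}, the modes of a subspace $V\subset\R$ of bounded order
span $L$.

Let $V_1,V_2\subset\R$ be subspaces such that the modes of each span
$L$. For $b,c\in\R$, the distribution $[b_n,c(w)]$ lies in
$\FF[w]\ot\sum_kV_{1\,(k)}c$. Hence $b_{(n)}c\in\sum_kV_{1\,(k)}c$.
Using skew-commutativity and repeating the argument, we get
\[
\R'=\FF[\d]\sum_kV_{1\,(k)}V_2 .
\]
The choice $V_1=V_2=V$ shows that $\R'$ has bounded locality, and taking
for $V_1=V_2$ a perfect subalgebra gives the last claim. The modes of
$\R'$ span $[L,L]=L$. The modes of a non-zero ideal $I$ of $\R'$ span a
non-zero $T$-stable ideal, hence also $L$. The choice $V_1=\R'$, $V_2=I$
gives $I=\R'$.
\end{proof}

\begin{remark}
If the algebra $A$ of a Cartan datum is finitely generated, then it is
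regular \cite{Se}, and $t\in A$. In general $t\notin A$ does occur, as
one sees from a ring of the kind studied in \cite{GL}. Let $y=e^x$,
$D=\d_x+y\d_y$, and $B=\FF(x,y)\cap\FF[[x]]$. Put
$O=\{\ph\in B\mid y\d_y\ph\in B\}$. Then $O$ is $D$-simple, since every
non-zero element has an iterated derivative which is a unit. The element
$u=(y-1-x)/x$ is not in $O$, but $u^2$ and $u^3$ are. Take $A=O[s]$,
$L=A\d_s+AD$, $T=\d_s$, $t=s+u$, and $e_f=f(t)-uf'(t)$. By \cite{J},
this is a Cartan datum.
\end{remark}

\section{Minimal Ideals Spanned by Local Distributions}\label{minimal}

In Sections \ref{minimal} and \ref{fields}, $L$ is a non-abelian minimal
ideal of a Lie algebra $\dd$, and $\F$ is an $N$-local family whose
modes span $L$. We write $U=U(\dd)$, with its standard filtration $U_r$.
Note that $L$ is perfect and has no center. It acts faithfully on every
$\dd$-module on which it acts non-trivially.

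\subsection{Two lemmas}

The first lemma is an adaptation of results of Posner \cite{P}.

\begin{lemma}\label{posner}
\begin{enumerate}
\item $L$ is not locally nilpotent.
\item Let $\dd$ act by derivations on a domain $A$. If $A$ has a least
non-zero $\dd$-stable ideal $H$, then $H=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\ne x\in L$. Then $x=\sum[u_ix,u_i'x]$, where $u_i,u_i'$ are
multiples of words in a finite subset of $\dd$, of total length at most
$c$ for each $i$. Let $W_k$ be the span of the images of $x$ under the
words of length at most $k$ in this subset. The Leibniz rule gives
$W_c\subset[W_c,W_{2c}]$. So the finite-dimensional space $W_{2c}$
generates a non-nilpotent subalgebra.

(2) Let $0\neq x\in H$. Then $H=A\cdot Ux=H^2$. The same argument gives
a finite-dimensional space $W_c\neq0$ with $W_c\subset HW_c$. By
Nakayama's lemma, $(1-h)W_c=0$ for some $h\in H$, so $h=1$.
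\end{proof}

\begin{lemma}\label{root}
Let $v\ne0$ be a distribution with values in a field
$\kappa\supset\FF$. Let $q_f(w)\in\kappa[w]$ be the value of $v$ on
$f(z)(z-w)^d$. Then the $q_f$ generate an ideal $((w-c)^k)$, where
$c\in\kappa$ and $0\le k\le d$.
\end{lemma}

\begin{proof}
Some $q_f$ has degree $d$. If $c\in\bar\kappa$ is a common root, then
$(z-c)^dv=0$. Two distinct common roots would give $v=0$. So the
greatest common divisor is $(w-c)^k$, and we may take $c\in\kappa$
because the characteristic is zero.
\end{proof}

\subsection{The realization theorem}

\begin{theorem}\label{realization}
Suppose that $\F$ is not degenerate. Then $\dd$ acts by derivations on a
field $K$, generated by $Ut$ for an element $t$ with $L(t)\ne0$, in such
a way that $\F$ consists of $t$-distributions of bounded order with
values in $\Der K$.
\end{theorem}

\begin{proof}
\emph{Step 1.} For $a,b,c\in\F$, the distribution $[a(z),[b(w),c(y)]]$
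is killed by $(w-y)^N$. By the Jacobi identity it is also killed by
$(z-w)^N(z-y)^N$. Therefore
\begin{equation}\label{quadratic}
(z-w)^{3N}\ad a(z)\,\ad b(w)=0 .
\end{equation}
Let $B$ be the image of $U(L)$ in $\End L$, and let $P=\bigoplus P_r$ be
its associated graded algebra. It is commutative, and $\dd$ acts on it
by derivations. Write $\bar x\in P_1$ for the class of $x\in L$.

Suppose that $P_r=0$. Then $B$ is spanned by products of fewer than $r$
modes. Applying \eqref{quadratic} to adjacent factors, we see that
$(z-w)^{3Nr}$ kills $\ad a(z)\,u\,\ad b(w)$ for all $u\in B$. Each
$\ad(u\,b(w))$ is a sum of terms $u'\ad b(w)\,u''$ with $u',u''\in B$,
so \eqref{deg} follows. Thus $P_r\ne0$ for all $r$.

\emph{Step 2.} Fix $0\ne x\in L$. The space $\{y\in L\mid\bar yP_r=0\}$
is $\dd$-stable and proper, so $\bar xP_r\ne0$ for all $r$. Put
$Y_j=\{\bar a_j\mid a\in\F\}$ and $Y=\sum_{j<3N}Y_j$. By
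\eqref{quadratic} we have $P_2=YP_1$, hence $P_{r+1}=Y^rP_1$. So
$\bar xY^r\ne0$ for all $r$, and there is $j$ with $\bar xY_j^n\ne0$ for
all $n$. By polarization there are $v^{(n)}\in\F$ with
$\bar x\,(\bar v^{(n)}_j)^n\ne0$.

Let $\wti P=\prod_{n\ge1}P$, with $P$ embedded diagonally. Let $v$ be
the $\wti P$-valued distribution $(\bar v^{(n)})_n$, and let
$C=\wti P[v_j^{-1}]$. Then $\dd$ acts on $C$, and $\bar x\ne0$ in $C$.
So $L$ embeds in $C$ as a $\dd$-module, and acts faithfully on $C$.

\emph{Step 3.} Let $\mathfrak a\subset\wti P[w]$ be the ideal generated
by the values of $v$ on the polynomials $f(z)(z-w)^{3N}$. By
\eqref{quadratic}, $\mathfrak a$ kills $\bar b(w)$ for all $b\in\F$.
Applying the derivations $a_f$, where $a\in\F$, we find that
$\mathfrak a^2$ kills $\overline{[a(z),b(w)]}$. So does $(z-w)^N$. By
Taylor's formula, so does $q(z)$ for every $q\in\mathfrak a^{N+1}$.

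Regard $a(z)$ as a distribution with values in $\Der\wti P$. Each value
of $q(z)a(z)$ acts on each factor $P$ as a derivation killing the
generators, so it is zero. Hence the ideal
$\mathfrak b=\mathfrak a^{N+1}C[z]$ satisfies
\begin{equation}\label{killed}
\mathfrak b\cdot a(z)=0\quad\text{in }\Der C,\qquad a\in\F .
\end{equation}
Since $v_j$ is invertible, Lemma \ref{root} applies in every residue
field of $C$. It shows that $z-w$ lies in every prime ideal of $C[z,w]$
containing $\mathfrak b(z)$ and $\mathfrak b(w)$. Thus, for some $d$,
\begin{equation}\label{null}
(z-w)^d\in(\mathfrak b(z),\mathfrak b(w)).
\end{equation}

\emph{Step 4.} The nilradical $\nn$ of $C$ and the minimal prime ideals
of $C$ are stable under all derivations, as the characteristic is zero.
Let $\B=C\cdot U(L)\subset\End C$. We claim that the ideal $\nn\B$ is
locally nilpotent. Take finitely many elements $\ph_iu_i$, where
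$\ph_i\in\nn$ and the $u_i$ are words of length at most $c$ in a finite
subset of $L$. A product of $n$ of them is a sum of terms
$(w_1\ph_{i_1})\cdots(w_n\ph_{i_n})\,w_0$, where the words $w_k$ have
total length at most $cn$. At least half of $w_1,\dots,w_n$ have length
at most $2c$. The corresponding factors lie in a fixed finite subset of
$\nn$, so the term vanishes for large $n$. This proves the claim, and
Lemma \ref{posner} gives $L\cap\nn\B=0$.

Suppose that $L(C)\subset\nn$. Then the image of $C$ is central in
$\B/\nn\B$. In this algebra $\mathfrak b$ kills $u\,b(z)$ for all
$u\in U(L)$ and $b\in\F$, by \eqref{killed}. Now \eqref{null} gives
\eqref{deg}, a contradiction.

So $L$ acts non-trivially on $C/\mathfrak p$ for some minimal prime
$\mathfrak p$. By \eqref{killed} and Lemma \ref{root}, the field of
fractions of $C/\mathfrak p$ contains an element $t$ such that
$(z-t)^{m+1}a(z)=0$ on this field, for some $m$ and all $a\in\F$. If
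$L(t)=0$, the same relation holds for every $u\,b(z)$, and \eqref{deg}
follows again. Thus $L(t)\ne0$. We take for $K$ the subfield generated
by $Ut$.
\end{proof}

\section{Lie Algebras of Vector Fields}\label{fields}

We now assume that $\F$ is not degenerate, and identify $L$ with a
subalgebra of $\Der K$ as in Theorem \ref{realization}.

\subsection{The isotropy algebra}

By a \emph{module} we mean a $K$-space $M$ with an action of $\dd$ such
that $D(\ph m)=D(\ph)m+\ph Dm$. Tensor operations on modules are taken
over $K$. The basic modules are the Lie algebra $E=KL\subset\Der K$ and
the space $\Omega$ of K\"ahler differentials of $K$ over $\FF$. Let
$E'\subset E^*$ be the image of $\Omega$, and let $\theta\in E'$ be the
image of $dt$. Then $E'=K\cdot U\theta$, and $E'$ separates the points
of $E$.

Let $\kk$ be the kernel of $K\ot_\FF L\to E$. An element
$\ga=\sum\ph_i\ot x_i$ of $\kk$ acts $K$-linearly on every module, by
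$m\mapsto\sum\ph_i(x_im)$. These operators preserve submodules and
commute with module maps. In particular, $\ga\cdot\ga'\in\kk$ acts as
the commutator $[\ga,\ga']$. On $E$ and $\Omega$ we have
\begin{equation}\label{isotropy}
\ga v=\sum v(\ph_i)x_i,\qquad \ga\eta=-\sum\eta(x_i)\,d\ph_i .
\end{equation}
So the image $\g$ of $\kk$ in $\End_KE$ is a Lie subalgebra and a
submodule of $E\ot E'$. The trace of $\ga$ on $E$ is $\sum x_i(\ph_i)$.

Fix a non-zero member of $\F$, of order $k$, and let $a\in E$ be its
leading coefficient. Its value on $(z-t)^{k+1}$, computed in
$K\ot_\FF L$, lies in $\kk$ and acts on $E$ as $-(k+1)!\,a\ot\theta$.
Hence $a\ot\theta\in\g$. We keep this vector $a$ throughout the section,
and put
\[
S=K\cdot Ua\subset E,\qquad \ff=K\cdot U(a\ot\theta)\subset\g .
\]
Since $S$ is a non-zero submodule, $\theta(S)\neq0$.

We shall use that the convolution algebra $\mathrm{Hom}_\FF(U,K)$ has
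no zero divisors. Indeed, it is a ring of formal power series by the PBW
theorem.

\begin{lemma}\label{transitive}
\begin{enumerate}
\item $\ff v=S$ for every non-zero $v\in E$. In particular, $S$ is the
least non-zero submodule of $E$.
\item If $S=E$, then $\al\circ\ff=E'$ for every non-zero $\al\in E'$.
\item A non-zero submodule of $E$ that is a subalgebra equals $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\ff v\subset S$. Let $\al\in E^*$ vanish on $\ff v$. Then the
functions $u\mapsto\al(ua)$ and $u\mapsto(u\theta)(v)$ have zero
convolution. The second is non-zero, so $\al(S)=0$. This proves (1). For
(2), apply the same argument to $u\mapsto\al(ua)$ and
$u\mapsto\ell(u\theta)$, where $\ell$ is a linear form on $E'$
vanishing on $\al\circ\ff$.

For (3), take $v$ in the submodule with $\theta(v)\ne0$. If $b\in\F$,
the $t$-distribution $[b(z),v]$ has coefficients
\begin{equation}\label{descent}
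[b_{[j]},v]-\theta(v)\,b_{[j-1]} .
\end{equation}
They lie in the submodule. By descending induction, so do all the
$b_{[j]}$.
\end{proof}

The next lemma is a form of a classical result, see \cite{GQS} and, in
infinite dimension, \cite{Ba}. We include a direct proof. Let $\fsl$ be
the traceless part of $E\ot E'$. Given a non-degenerate skew form on
$E$, let $\fsp$ be the algebra of finite rank operators preserving it.

\begin{lemma}\label{rankone}
If $S=E$, then $\g$ is one of $E\ot E'$, $\fsl$, $\fsp$,
$\fsp\oplus K1$.
\end{lemma}

\begin{proof}
We use Lemma \ref{transitive}(1),(2) throughout. If $\theta(a)\neq0$,
decompose $\g$ under $\ad(a\ot\theta)$. We find that $\g$ contains
$\ker\theta\ot\theta$ and $a\ot a^\perp$, so $\g=E\ot E'$.

Let $\theta(a)=0$. Choose $X\in\g$ such that $b=Xa$ has $\theta(b)=1$.
Subtracting a multiple of $a\ot\theta$ from $[a\ot\theta,X]$, we get
$h=a\ot\eta-b\ot\theta\in\g$ with $\eta(a)=1$ and $\eta(b)=0$. Let
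$E_0=\{\theta,\eta\}^\perp\subset E$ and $E_0'=\{a,b\}^\perp\subset E'$.
In the grading by $\ad h$ we have $\g_2=Ka\ot\theta$,
$\g_{-2}=Kb\ot\eta$, and
\[
\g_1=\{w\ot\theta+a\ot\be\mid(w,\be)\in G\},\qquad
\g_{-1}=\{b\ot\be-w\ot\eta\mid(w,\be)\in G\}.
\]
Here $G\subset E_0\oplus E_0'$ projects onto both summands. Computing
$[[\g_1,\g_{-1}],\g_1]$, we see that for any three elements of $G$
\begin{equation}\label{triple}
\bigl(\be'(w'')w+\be(w'')w'+\be'(w)w'',\
-\be(w')\be''-\be''(w)\be'-\be''(w')\be\bigr)\in G .
\end{equation}

If $G$ contains $(w,0)\neq0$, then by \eqref{triple} it contains all
pairs $(0,\be'(w)\be''+\be''(w)\be')$. If it contains $(0,\be)\ne0$, it
contains all pairs $(\be(w')w''+\be(w'')w',0)$. In both cases
$G=E_0\oplus E_0'$, and $\g\supset\fsl$.

Otherwise $G$ is the graph of an isomorphism $w\mapsto\be_w$. Taking
three equal pairs in \eqref{triple} gives $\be_w(w)=0$. Define a
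non-degenerate skew form by $\om(w,w')=\be_w(w')$, $\om(a,b)=1$ and
$E_0\perp\{a,b\}$. The $\g_i$ with $i\ne0$ generate $\fsp$, which is
therefore an ideal of $\g$. So every element of $\g$ multiplies $\om$ by
a scalar. If $\dim E=\infty$, this scalar is zero, since the element has
finite rank.
\end{proof}

\begin{proposition}\label{geometries}
One of the following cases occurs.
\begin{itemize}
\item[$(W)$] $S=E$, and the trace is non-zero on $\g$.
\item[$(S)$] $S=E$, $\dim E\ge3$, and $\g=\fsl$.
\item[$(H)$] $S=E$, and $\g=\fsp$. Put $\N=\Lambda^2E/\g\Lambda^2E$, and
let $\om:\Lambda^2S\to\N$ be the projection.
\item[$(K)$] $S\ne E$. Put $\N=E/S$, and let $\om:\Lambda^2S\to\N$ be
induced by the bracket.
\end{itemize}
In the last two cases $\N=Ke$ is one-dimensional and $\om$ is
non-degenerate. Moreover, the linear forms $\om(s,\cdot)/e$, $s\in S$,
are exactly the restrictions to $S$ of the elements of $E'$.
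\end{proposition}

\begin{proof}
The list of cases comes from Lemma \ref{rankone}. Let $\be$ be an
$\ff$-invariant skew form on $S$. Invariance under $a\ot\theta$ gives
$\be(a,\cdot)=c\,\theta|_S$ for some $c\in K$. If $c=0$, the radical of
$\be$ contains $\ff a=S$. So these forms make up a space of dimension at
most one, and the non-zero ones are non-degenerate. This gives
$\dim\N=1$ in case $(H)$.

In case $(K)$, $\om\ne0$ by Lemma \ref{transitive}(3), and $\ff$ acts
trivially on $E/S$. Hence $\om$ is non-degenerate and its image $E_2/S$
is one-dimensional. The bracket induces a module map
$S\ot E_2/S\to E/E_2$, which vanishes because $\ff S=S$. So $E_2$ is a
subalgebra, and $E_2=E$.

Finally, the forms $\om(s,\cdot)/e$ make up a submodule of $S^*$
isomorphic to $S\ot\N^*$. It is irreducible and contains $\theta|_S$,
which generates $E'|_S$.
\end{proof}

\subsection{Leading coefficients}

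Let $M_0$ be a $\dd$-stable $\FF$-subspace of a module $M$. Let
$\lead M_0\subset M$ consist of zero and the leading coefficients of all
$M_0$-valued $t$-distributions. It is an $\FF$-subspace, since replacing
$f$ by $f'$ raises the order and keeps the leading coefficient.
Multiplying a distribution by $z$ multiplies its leading coefficient by
$t$. Applying $x\in L$ to a distribution of order $k$ with leading
coefficient $m$ gives one of order at most $k+1$, with $(k+1)$-st
coefficient $x(t)m$. So $\lead M_0$ is a module over the algebra
\[
A_0=\FF[t,L(t)]\subset K .
\]
By \eqref{top}, if $m\in\lead M_0$ and $m'\in\lead M_0'$, then
\begin{equation}\label{product}
A_0\,m\ot m'\ \text{ lies in the image of }\
M_0\ot_\FF M_0'\to M\ot M' .
\end{equation}

Let $\Phi_r$ be the $\FF[t]$-span of the products
$(u_1t)\cdots(u_st)$ with $u_i\in U_{r_i}$, $r_i\geq1$ and
$\sum r_i\le r$. Then $\Phi_0=\FF[t]$, $\Phi_r\Phi_s\subset\Phi_{r+s}$
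and $\dd\Phi_r\subset\Phi_{r+1}$. The union of the $\Phi_r$ contains
$A_0$ and generates the field $K$.

\begin{lemma}\label{conductor}
There is a non-zero $\psi\in A_0$ such that
$\psi^{2r+1}\Phi_r\subset A_0$ for all $r$. In particular, $K$ is the
field of fractions of $A_0$.
\end{lemma}

\begin{proof}
Let $Q$ be the $\FF$-subalgebra of the symmetric algebra
$\mathrm{Sym}\,E$ generated by $L$, and let $Q_2$ be its quadratic part.
The form $\theta$ extends to a $K$-algebra homomorphism
$\mathrm{Sym}\,E\to K$, which maps $Q$ into $A_0$. We first find $p$
with
\[
\FF[t]\,p\subset Q_2,\qquad\theta(p)\ne0 .
\]
By \eqref{product}, $\FF[t]a^2\subset Q_2$. If $\theta(a)\ne0$, take
$p=a^2$.

Let $\theta(a)=0$, and let $b\in\F$ have order $k$ and leading
coefficient $a$. On $\mathrm{Sym}^2E$ the element $b_f$ acts as
$\sum_j(f^{(j)}(t)\rho_j-f^{(j+1)}(t)\varepsilon_j)$. Here $\rho_j$ is
the Lie derivative along $b_{[j]}$, and $\varepsilon_j$ is the action of
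$b_{[j]}\ot\theta$. Since $\rho_k$ commutes with $t$, the only term of
total order $2k+2$ in the composition $b_fb_g$ is
$f^{(k+1)}g^{(k+1)}\varepsilon_k^2$, and there are no higher terms. By
\eqref{top}, the operator
\[
\be=\tfrac12\varepsilon_k^2:\ vv'\mapsto\theta(v)\theta(v')\,a^2
\]
preserves $Q_2$. So do all the $K$-linear operators $u\be$, $u\in U$.
The function $u\mapsto\theta((u\be)(a^2))$ is the convolution of two
copies of $u\mapsto\theta(ua)$ and two copies of $u\mapsto(u\theta)(a)$.
It is therefore non-zero, and we take $p=(u\be)(a^2)$ for a suitable
$u$.

For $D\in\dd$ we have $D(\ph)p^{n+1}=pD(\ph p^n)-n\ph p^nD(p)$. By
induction, $(U_rt)\,p^{r+1}\subset Q$. Hence
$\Phi_r\,p^{2r+1}\subset Q$, and we put $\psi=\theta(p)$.
\end{proof}

\begin{lemma}\label{stabilizer}
If $\ga,\ga'\in\kk$ map $E$ into $\ker\theta$, then $[\ga,\ga']$
preserves $K\cdot\lead M_0$.
\end{lemma}

\begin{proof}
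Put $\bar M=M/K\cdot\lead M_0$. For an $M_0$-valued $t$-distribution $b$
of order at most $k$, the class of $b_{[k-1]}$ in $\bar M$ depends only
on $b_{[k]}$. This defines an $\FF$-linear map
$\sigma:\lead M_0\to\bar M$. For $\ph\in A_0$ put
$\delta_\ph(m)=\sigma(\ph m)-\ph\sigma(m)$. Considering the
distributions $zb$ and $xb$, where $x\in L$, we find
\[
\delta_t(m)=0,\qquad\delta_{x(t)}(m)=xm\quad\text{in }\bar M .
\]
These maps are $A_0$-linear in $m$. The identity
$\delta_{\ph\chi}(m)=\delta_\ph(\chi m)+\ph\delta_\chi(m)$ then shows
that every $\delta_\ph$ is $A_0$-linear, and that
$\ph\mapsto\delta_\ph(m)$ is a derivation. By Lemma \ref{conductor} it
extends to $K$. So for each $m\in\lead M_0$ there is a $K$-linear map
$\Omega\to\bar M$ sending $x(dt)$ to $xm$ for all $x\in L$.

It follows that an element of $\kk$ which kills $dt$ preserves
$K\cdot\lead M_0$. The forms $\ga(dt)$ and $\ga'(dt)$ vanish on $E$, so
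$\kk$ kills them by \eqref{isotropy}. Hence $[\ga,\ga']$ kills $dt$.
\end{proof}

\subsection{Absorption}

We need a single function that multiplies a whole space, such as $L$,
into itself. This requires uniform control of denominators.

A subset of $K$ is \emph{bounded} if it lies in $\chi^{-1}\Phi_s$ for
some $s$ and some non-zero $\chi\in A_0$. Finite sets are bounded. If
$Y,Y'$ are bounded, so are $Y+Y'$, $YY'$ and $\dd Y$. A subset $X$ of
$E$ is \emph{bounded} if it lies in the $\FF$-span of $YL$ for a bounded
$Y$. Then $[\dd,X]$ is bounded, and so is $\al(X)$ for every
$\al\in E'$.

We say that $M_0$ \emph{absorbs} a subset $X\subset M$ if there is a
non-zero $\psi_0\in A_0$ with the following property. For every non-zero
$\psi\in\psi_0A_0$ and every $r$,
\[
\psi^k\Phi_rX\subset M_0\qquad\text{for all large }k .
\]
By Lemma \ref{conductor}, $M_0$ absorbs $m$ whenever $A_0m\subset M_0$.

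Call a class $\X$ of subsets of a module \emph{stable} if it is closed
under taking subsets, finite unions and $\FF$-spans, under
multiplication by bounded subsets of $K$, and under $X\mapsto\dd X$.

\begin{lemma}\label{absorb}
\begin{enumerate}
\item The sets absorbed by $M_0$ form a stable class. In particular,
$\kk$ maps absorbed sets to absorbed sets, one element of $\kk$ at a
time, and the absorbed elements form a submodule.
\item A stable class of subsets of $E$ that contains all one-element
sets contains $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) To multiply by $\chi^{-1}\Phi_s$, replace $\psi_0$ by $\psi_0\chi$.
To apply $D\in\dd$, use
\[
\psi^k\ph\,Dm=D(\psi^k\ph m)-\psi^{k-1}(\psi D\ph+k\ph D\psi)\,m .
\]
The remaining properties are clear.

(2) Take $v\in L$ with $\theta(v)\ne0$. The class contains the span of
$\FF[t][L,v]$, hence the set of all the elements \eqref{descent}. Let
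$X_j=\{b_{[j]}\mid b\in\F\}$. Since the orders are bounded, $X_j=0$ for
large $j$. By descending induction the class contains every $X_j$, and
therefore $L$.
\end{proof}

If $M_0$ absorbs itself, then its \emph{ring of multipliers}
$\{\ph\in K\mid\ph M_0\subset M_0\}$ contains $\chi\FF[t]$ for some
$\chi\ne0$. This ring is $\dd$-stable, so its field of fractions is $K$.

\subsection{The four types}

Let $\wti E=E\oplus K$ be the module with operations
\[
\ph(v,c)=(\ph v,\ph c+v(\ph)),\qquad D(v,c)=([D,v],Dc).
\]
It has the submodule $(0,K)\simeq K$, with quotient $E$. We embed $L$ in
$\wti E$ by $x\mapsto(x,0)$. For $\ga=\sum\ph_i\ot x_i\in\kk$ we have
\begin{equation}\label{trace}
\sum\ph_i(x_i,0)=(0,\tr\ga).
\end{equation}
The formula $\curl((u,c)\wedge(v,c'))=[u,v]+cv-c'u$ defines an
$\FF$-linear map $\Lambda^2\wti E\to E$, which sends $x\wedge y$ to
$[x,y]$ for $x,y\in L$.

\begin{proposition}\label{typeW}
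In case $(W)$, $L$ absorbs itself. Hence it is of type $W$ over its ring
of multipliers.
\end{proposition}

\begin{proof}
The module $E$ is irreducible. By Lemma \ref{absorb}, it is enough to
show that $L$ absorbs a non-zero vector. If $u,v\in\lead L$, then
$\theta(u)v+\theta(v)u\in L$ by \eqref{top} and \eqref{bracket}. So
$A_0\theta(a)a\subset L$, and we may assume that $\theta(a)=0$. Then
$\dim E\geq2$, and $\g$ is $E\ot E'$ or $\fsp\oplus K1$.

We claim that some element of $\kk$ acts trivially on $E$ but not on
$\wti E$. Otherwise $\wti E$ is a $\g$-module. The derived algebra $\g'$
is a directed union of finite-dimensional simple algebras, which act by
operators of finite rank. By complete reducibility, the submodule
$\g'\wti E$ is a complement to $(0,K)$. Let $\xi:\wti E\to K$ be the
projection along it. For $x,y\in L$ we have $\xi([x,y])=x(\xi(y))$. The
left side is skew, and the right side extends $K$-linearly in $x$. So we
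obtain an invariant $K$-bilinear form on $E$. Our $\g$ preserves no
non-zero form, hence $\xi$ vanishes on $[L,L]=L$. By \eqref{trace} the
trace vanishes on $\g$, a contradiction.

An element of $\kk$ acting trivially on $E$ acts on $\wti E$ by
$(v,c)\mapsto(0,\al(v))$. The forms $\al$ that occur make up a non-zero
submodule of $E^*$, so they have no common kernel. Choose such a $\ga$
with $\al(a)\ne0$. For both types of $\g$ there is also $\ga'\in\kk$
with $\ga'E\subset\ker\theta$ and $\ga'a=a$. (In the second case $\theta$
is proportional to $\om(a,\cdot)$, and one takes $(1+h)/2$ with
$h\in\fsp$, $ha=a$.)

Viewed in $\wti E$, a distribution $b\in\F$ has coefficients
$(b_{[j]},-\theta(b_{[j-1]}))$. So $\lead L$, computed in $\wti E$,
contains an element $\tilde a=(a,c)$. By Lemma \ref{stabilizer}, its
$K$-span contains $[\ga,\ga']\tilde a=(0,\al(a))$. By \eqref{product},
the image of $\Lambda^2_\FF L$ in $\Lambda^2\wti E$ absorbs
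$(0,1)\wedge\tilde a$. Since $\curl(\ph\,(0,1)\wedge\tilde a)=\ph a$,
it follows that $L$ absorbs $a$.
\end{proof}

\begin{proposition}\label{typeS}
In case $(S)$, the image $\Lambda$ of $\Lambda^2_\FF L$ in $\Lambda^2E$
absorbs itself, and $L$ is of type $S$ over the ring of multipliers of
$\Lambda$.
\end{proposition}

\begin{proof}
Here $\theta(a)=\tr(a\ot\theta)=0$. Take $u\in\ker\theta$ independent of
$a$, and let $\al,\al'\in E'$ be dual to $a,u$. The operators $u\ot\al$
and $a\ot\al-u\ot\al'$ lie in $\g$, and their commutator sends $a$ to
$2u$. By Lemma \ref{stabilizer}, $\lead L$ contains two independent
vectors. By \eqref{product}, $\Lambda$ absorbs a non-zero bivector.
Since $\Lambda^2E$ is irreducible under $\fsl$, it absorbs every
bivector.

Let $\X$ be the class of bounded sets $X\subset E$ such that $X\wedge w$
is absorbed for each $w\in E$. We claim that $\X$ is stable. Only
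closure under $\dd$ needs proof. Let $X\in\X$ and $w\in E$. Choose
$\al\in E'$ and $v\in E$ with $\al(w)=0$ and $\al(v)=1$. Apply
$w\ot\al\in\g$ to the absorbed set $\dd(X\wedge v)$. We find that the
elements
\[
[D,y]\wedge w+\al(y)\,w\wedge[D,v]+\al([D,y])\,w\wedge v
+\al([D,v])\,y\wedge w,
\]
where $D\in\dd$ and $y\in X$, form an absorbed set. The last two terms
also run through absorbed sets. If $X=\{y\}$, we may choose $\al(y)=0$,
because $\dim E\ge3$. Hence $[\dd,y]\wedge w$ is absorbed for all
$y,w\in E$. This takes care of the second term for general $X$, and
proves the claim.

By Lemma \ref{absorb}(2), $L\in\X$. So the stable class of all $X$ such
that $L\wedge X$ is absorbed contains the one-element sets. It therefore
contains $L$, and $\Lambda$ absorbs itself.

Let $A$ be the ring of multipliers of $\Lambda$, and let $\LL=AL$. Since
the trace vanishes on $\g$, the formula $\dv(\ph x)=x(\ph)$, for
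$\ph\in A$ and $x\in L$, defines a divergence on $\LL$. The image of
$\Lambda^2_A\LL$ in $\Lambda^2E$ is $A\Lambda=\Lambda$. Hence
$\curl\Lambda^2_A\LL=[L,L]=L$.
\end{proof}

\begin{proposition}\label{typeJ}
In cases $(H)$ and $(K)$, $L$ comes from a Jacobi bracket over a
$\dd$-stable ring $A$ with field of fractions $K$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We construct a $\dd$-invariant Jacobi bracket on $\N$
over $K$, and a perfect $\dd$-stable subalgebra $\wti L\subset\N$ that
$h\mapsto X_h$ maps onto $L$.

In case $(K)$, every $h\in E/S$ has a unique representative $X_h$ with
$[X_h,S]\subset S$. Uniqueness holds because $\om$ is non-degenerate.
For existence, write $h=\ph\bar x$ with $x\in L$. By Proposition
\ref{geometries} there is $s\in S$ with
$\om(s,\cdot)=d\ph|_S\ot\bar x$, and we take $X_h=\ph x+s$. Let
$\{h,k\}$ be the class of $[X_h,X_k]$, and let $\wti L$ be the image of
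$L$.

In case $(H)$, $\kk$ acts trivially on $\N$. So the action of $L$ on
$\N$ extends $K$-linearly to a flat connection $\nabla$ along $E$. The
$3$-form $d_\nabla\om$ is $\fsp$-invariant, hence zero. Together with
the invariance of $\om$, this gives $\nabla_v\,\om(x,y)=\om(v,[x,y])$
for $x,y\in L$. Define $X_h$ by $\om(v,X_h)=\nabla_vh$. It exists for
$h=\om(x,y)$, where it equals $[x,y]$. By Proposition \ref{geometries}
it then exists for all $h$. Put $\{h,k\}=\om(X_h,X_k)=\nabla_{X_h}k$.
As usual, this is a Lie bracket because $\om$ is closed and $\nabla$ is
flat. Let $\wti L$ be the $\FF$-span of $\om(L,L)$.

\emph{Step 2.} Call $Ye\subset\N$ bounded if $Y$ is bounded. We may take
$e=\om(s,s')$ with $s,s'\in S$. Then
$De=\om([D,s],s')+\om(s,[D,s'])$, so $\dd e$ is bounded by the last
statement of Proposition \ref{geometries}. Hence the bounded subsets of
$\N$ form a stable class.

We claim that $\wti L$ is bounded. In case $(K)$, apply Lemma
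\ref{absorb}(2) to the class of sets $X$ with bounded image in $E/S$. In
case $(H)$, apply it to the class of sets $X$ such that $\om(L,X)$ is
bounded. This class contains the one-element sets by Proposition
\ref{geometries}.

\emph{Step 3.} The Wronskian
\[
W(\ph e,\chi e)=(\ph\,d\chi-\chi\,d\ph)\ot e^2\in\Omega\ot\N^{\ot2}
\]
does not depend on $e$ and is $\dd$-equivariant. The bracket factors
through it. Indeed, identify $\N$ with $K$ by means of $e$. By
\eqref{jacobi},
$\{\ph,\chi\}=\Pi(d\ph\wedge d\chi)+\ph X_e(\chi)-\chi X_e(\ph)$ for a
linear form $\Pi$ on $\Lambda^2\Omega$. So the $\FF$-linear map
$\delta(\eta)=\frac12\Pi(d\eta)+\eta(X_e)$ satisfies
$\delta W(h,k)=\{h,k\}$. Let $\Lambda$ be the $\FF$-span of
$W(\wti L,\wti L)$. Then $\delta\Lambda=\wti L$.

There are non-zero $\wti L$-valued $t$-distributions, namely $\bar b(z)$
or $\om(b(z),y)$ for suitable $b\in\F$ and $y\in L$. For
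$f,g\in\FF[t]$ we have
\[
W(fh,gk)=fg\,W(h,k)+(fg'-f'g)\,dt\ot hk .
\]
By \eqref{top}, $A_0\,dt\ot h^2\subset\Lambda$ for every
$h\in\lead\wti L$. So $\Lambda$ absorbs $dt\ot e^2$. Applying $\dd$
repeatedly, and using that $\dd e$ is bounded, we see that it absorbs
$d(U_rt)\ot e^2$ for each $r$. By the Leibniz rule it absorbs
$dY\ot e^2$ for every bounded $Y$. By Step 2, it absorbs both $\Lambda$
and $d\Phi_1\ot\wti L\wti L$.

Choose $\psi$ suitable for both sets. All the forms $d(\psi^kf(t))$ lie
in the span of $\psi^{k-1}\Phi_s\,d\Phi_1$, where $s$ depends only on
$\psi$. Hence the $\dd$-stable ring
\[
A_1=\{\ph\in K\mid\ph\Lambda\subset\Lambda,\ \
d\ph\ot\wti L\wti L\subset\Lambda\}
\]
contains $\psi^k\FF[t]$ for large $k$. Put $\PP=A_1\wti L$. Since
\[
W(\ph h,\chi k)=\ph\chi\,W(h,k)+(\ph\,d\chi-\chi\,d\ph)\ot hk,
\]
we have $W(\PP,\PP)\subset\Lambda$. Thus $\PP$ is a Lie algebra with
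derived algebra $\wti L$. Its ring of multipliers $A\supset A_1$ is
stable under $\dd$ and, by \eqref{jacobi}, under all $X_h$ with
$h\in\PP$. So $\PP$ carries a Jacobi bracket over $A$, and the
$X_{\{h,k\}}$ span $L$.
\end{proof}

\begin{theorem}\label{cartan}
Let $L$ be a non-abelian minimal ideal of a Lie algebra $\dd$, spanned
by the modes of an $N$-local family $\F$ that is not degenerate. Then
$\dd$ acts by derivations on a domain $A$ with no non-trivial
$\dd$-stable ideals, and $L$ is of Cartan type over $A$. The family $\F$
consists of $t$-distributions, where $t$ is subintegral over $A$ and
$L(t)\neq0$.
\end{theorem}

\begin{proof}
Take $A$ from Propositions \ref{typeW}--\ref{typeJ}. Let $I$ be a
non-zero $\dd$-stable ideal of $A$. The images $\Delta(I^3)$ under the
operators \eqref{Delta} span a $\dd$-stable subspace of $L$. It is
non-zero, because
$\sum_i(-1)^i\binom3i\chi^{3-i}\Delta(\chi^i)=0$ for $\chi\in I^3$, and
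some $\Delta(1)$ is non-zero. So it equals $L$. Since the $\Delta$ have
order at most two, $L(A)\subset I$. Thus $A\cdot L(A)$ is the least
non-zero $\dd$-stable ideal. It equals $A$ by Lemma \ref{posner}.

Now write $1=\sum\ph_i\,b^i_{g_i}(\chi_i)$, with $\ph_i,\chi_i\in A$,
$b^i\in\F$ and $g_i\in\FF[z]$. The $t$-distribution
$f\mapsto\sum\ph_i\,b^i_{fg_i}(\chi_i)$ shows that $t$ is subintegral.
\end{proof}

\section{Simple Lie Conformal Algebras of Bounded Locality}\label{conformal}

\subsection{The annihilation algebra}

Let $R=\FF[\d]V$ be a simple Lie conformal algebra with $V_{(n)}V=0$ for
$n\ge N$. Its annihilation algebra is $\A=R[z]/(\d+\d_z)R[z]$; we do not
complete it. Let $a_f$ be the class of $af(z)$. The bracket is given by
\eqref{ope}, and $Ta_f=a_{f'}$ is a locally nilpotent derivation. The
algebra $\A$ acts on $R$ by $a_n\cdot b=a_{(n)}b$, see \cite{K1}. By
\eqref{ope} and Taylor's formula, this action is related to the adjoint
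action by
\begin{equation}\label{taylor}
u\,b(w)=\sum_k\frac{w^k}{k!}\,\bigl((T^ku)\cdot b\bigr)(w),\qquad
u\in U(\A),\ b\in R.
\end{equation}

Since $R$ is simple, $\A$ is non-zero and perfect. For an ideal $J$ of
$\A$, the elements of $R$ with all modes in $J$ form an ideal $R_J$.
Hence $R_J=0$ unless $J=\A$. In particular, if $L$ is the quotient of
$\A$ by its center, then $R$ embeds in the space of $L$-valued
distributions. We regard $V$ as an $N$-local family whose modes span
$L$.

\begin{lemma}[cf.\ \cite{DK,FK}]\label{Tsimple}
$L$ is a non-abelian minimal ideal of $\dd=\FF T\ltimes L$.
\end{lemma}

\begin{proof}
A non-central $T$-stable ideal $J$ of $\A$ contains a non-central
element $x$ such that $Tx$ is central. By \eqref{taylor} and descending
induction, $((T^kx)\cdot b)(w)=0$ for all $k\ge1$. So
$[x,b(w)]=(x\cdot b)(w)$, which is non-zero for some $b$. Hence
$R_J\ne0$ and $J=\A$.
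\end{proof}

\begin{lemma}\label{current}
If the family $V$ is degenerate, then $R\simeq\Cur\fs$ for a simple Lie
algebra $\fs$.
\end{lemma}

\begin{proof}
Let $a,b\in V$ and $u\in U(\A)$. Use \eqref{deg}, \eqref{taylor} and
induction on the least $k$ with $T^ku=0$. We get
$(z-w)^d[a(z),(u\cdot b)(w)]=0$ in $L$. So $a_{(n)}(u\cdot b)=0$ for
$n\ge d$. Thus the annihilator $I$ of the $\A$-module $U(\A)\cdot V$ is
a proper ideal containing almost all modes of each element of $R$.

Fix $0\neq b\in R$. An ideal containing $I$ is proper if and only if it
misses one of the finitely many modes of $b$ outside $I$. By Zorn's
lemma, $I$ lies in a maximal ideal. The quotient $\fs$ by this ideal is
simple. The homomorphism $\A\to\fs[z]$, $x\mapsto\overline{e^{zT}x}$,
induces a non-zero homomorphism
\[
R\to\Cur\fs,\qquad a\mapsto\sum_n\frac{(-\d)^n}{n!}\,\bar a_n .
\]
It is injective, and we identify $R$ with its image.

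Let $\fs_k$ be the space of coefficients of $\d^k$ in the elements of
$R$ of degree at most $k$. If $b=\d^ky+\cdots$ is such an element, then
$a_{(n)}b=\d^k[\bar a_n,y]+\cdots$. So $\fs_k$ is an ideal, and
$\fs_k=\fs$ for some $k$. Given $x,y\in\fs$, choose $a=\d^kx+\cdots$ and
$b=\d^ky+\cdots$ in $R$. The coefficient of $\la^{2k}$ in $[a_\la b]$ is
$\pm[x,y]$. Hence $\fs\subset R$.
\end{proof}

\subsection{The classification theorems}

\begin{proof}[Proof of Theorem \ref{main}]
The algebras on the list are simple and have bounded locality, by
Section \ref{examples} and Lemma \ref{reconstruction}. Conversely, let
$R$ be as above. By Lemma \ref{current} we may assume that $V$ is not
degenerate. By Lemma \ref{Tsimple}, Theorem \ref{cartan} applies and
gives $A$ and $t$. Comparing the highest coefficients in
$[T,a_f]=a_{f'}$, for a non-zero $a\in V$, we get $T(t)=1$. So $(L,T,t)$
is a Cartan datum, and $R$ is a perfect subalgebra of $\R$ whose modes
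span $L$. By Lemma \ref{reconstruction}, $R=R(L,T,t)$.
\end{proof}

\begin{lemma}\label{scalar}
Let $L$ be central simple and let $\F\ne0$ be degenerate. Then there are
$c\in\FF$ and $d$ such that $(z-c)^da(z)=0$ for all $a\in\F$.
\end{lemma}

\begin{proof}
By the Jacobson density theorem, \eqref{deg} implies that
$(z-w)^d\,b(z)\ot a(w)=0$ in $L\ot_\FF L$ for all $a,b\in\F$. Fix
$b\ne0$, and apply to the first factor a linear form that does not kill
$b$. The claim now follows from Lemma \ref{root}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainlie}]
A family as in the theorem is not degenerate, by Lemma \ref{scalar}. So
Theorem \ref{cartan} applies with $\dd=L$. Conversely, let $L$ be of
Cartan type over $A$. Choose $t\in A$ with $L(t)\ne0$, and apply Lemma
\ref{spanned}. The kernel of a non-zero $t$-distribution consists of
solutions of a non-zero linear differential equation, so it is
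finite-dimensional. Hence its modes span an infinite-dimensional space.
\end{proof}

\begin{corollary}\label{kirillov}
Let a central simple Lie algebra $L$ be a module over a commutative
algebra $O$. Suppose that the bracket is a differential operator over
$O$, of order at most $n$ in each argument. Then either $L$ is of Cartan
type over a differentially simple algebra, or every element of $O$ acts
on $L$ as a scalar plus a nilpotent operator.
\end{corollary}

\begin{proof}
Let $\ph\in O$. The distributions $f\mapsto f(\ph)x$, $x\in L$, form a
$(2n+1)$-local family, since their commutators are killed by
$(z-\ph)^{n+1}$ and $(w-\ph)^{n+1}$. If this family is degenerate, then
$(\ph-c)^dL=0$ by Lemma \ref{scalar}. Otherwise Theorem \ref{cartan}
applies.
\end{proof}

\end{document}
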